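\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,fullpage}
\makeatletter
\def\paragraph{\@startsection{paragraph}{4}\z@\z@{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\title[Symplectic packings by toric domains]{Almost every symplectic K3 surface is filled by any toric domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study symplectic packings of tori and hyperk\"ahler manifolds by shapes other than balls and ellipsoids. When the symplectic class is irrational, we show that volume is the only obstruction to embedding a finite disjoint union of complete toric domains, for instance polydiscs of arbitrary sizes. This holds for tori of dimension at least four, K3 surfaces and all known hyperk\"ahler manifolds. It fails for general shapes: some star-shaped domains of $\R^4$ have arbitrarily small volume and embed in no linear torus of volume one. The first result combines an explicit construction, valid on an open set of periods, with the ergodicity of the mapping class group action. The second uses ECH capacities on the universal cover.
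\end{abstract}

\section{Introduction}

This article is about full symplectic packings. A compact set $K\subset\R^{2n}$ \emph{embeds} in a symplectic manifold $(M,\omega)$ if some neighbourhood of $K$ embeds symplectically. This requires $\vol K<\vol M$, where $\vol M=\int_M\omega^n/n!$. Holomorphic curves often give further obstructions, even for unions of balls \cite{gromov,mp,biran}. Tori and K3 surfaces have complex structures without any curves, and one may ask whether they impose any condition besides the volume. See \cite[Section 9]{schlenk-survey} for a survey of the case of tori.

Latschev, McDuff and Schlenk \cite{lms} filled most linear $4$-tori by one ball. Entov and Verbitsky proved that packings by balls \cite{ev1} and by ellipsoids \cite{ev2} are unobstructed in all linear tori and hyperk\"ahler manifolds. They also considered arbitrary shapes. Call a class \emph{irrational} if it is not a real multiple of a rational class; almost every class is irrational. They showed in \cite{ev1} that the proportion of $M$ filled by a given shape is the same for all irrational forms in a deformation class, and that it equals $1$ for equal polydiscs in a torus. To our knowledge, it was not known whether a cube fills an irrational K3 surface, nor whether any star-shaped domain fails to fill an irrational torus.

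We answer both questions. A \emph{complete toric domain} is a compact set $X\subset\C^n$ such that $(t_1z_1,\dots,t_nz_n)\in X$ whenever $z\in X$ and all $|t_j|\leq1$. Examples are ellipsoids, polydiscs, concave toric domains, and all convex bodies invariant under the standard torus action.

\begin{thm}\label{main}
Let $(M,\omega)$, of real dimension $2n\geq4$, be one of the following:
\begin{enumerate}
\item a torus with a linear symplectic form;
\item a hyperk\"ahler manifold with a K\"ahler form, some deformation of which has a holomorphic Lagrangian fibration.
\end{enumerate}
Suppose that $[\omega]$ is irrational. Then a finite disjoint union $K$ of complete toric domains of $\C^n$ embeds in $(M,\omega)$ if and only if $\vol K<\vol M$.
\end{thm}

Here hyperk\"ahler means irreducible holomorphic symplectic. Case (2) contains K3 surfaces and all known deformation types. According to the recent preprint \cite{syz} on the SYZ conjecture, which we do not use, it contains every hyperk\"ahler manifold with $b_2\geq5$.

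The proof follows the plan by which Lequen \cite{lequen} found Levi-flat hypersurfaces in almost every K3 surface. One makes an explicit construction for a set of periods of positive measure, there the gluing of Koike and Uehara \cite{ku}, and spreads it with the ergodicity of the mapping class group action. This use of ergodicity is due to Verbitsky \cite{verbitsky-ergodic}, and Entov and Verbitsky \cite{ev1} introduced it, with Ratner's theorem, into packing problems. What is new here is the construction. It winds a toric domain around a very small symplectic $2$-torus with almost no loss of volume. Such tori appear when a Lagrangian fibration is perturbed.

Some hypothesis on the shape is necessary. Let $c_j$ denote the $j$-th ECH capacity.

\begin{thm}\label{rigid}
If a smooth star-shaped domain $D\subset\R^4$ embeds in a linear symplectic torus of volume $V$, then $c_j(D)^2\leq4jV$ for every $j\geq1$. Consequently, for every $\eps>0$ there is such a domain, of volume less than $\eps$, which embeds in no linear $4$-torus of volume at most $1$, rational or not.
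\end{thm}

The two proofs have a consequence in which no irrationality appears. Let $p_k(X,W)$ be the supremum of the proportions of the volume of $W$ filled by $k$ disjoint symplectic images of one rescaling of $X$.

\begin{coro}\label{cor}
If $X\subset\C^n$, $n\geq2$, is a complete toric domain of positive volume and $W$ is a symplectic $2n$-manifold of finite volume, then $p_k(X,W)\to1$ as $k\to\infty$. On the other hand, for every $\eps>0$ there is a smooth star-shaped domain $D\subset\R^4$ with $p_k(D,B^4)\leq\eps$ for all $k$.
\end{coro}

We do not know whether Theorem \ref{main} extends to rational classes or to all convex bodies. Nor do we know an analogue of Theorem \ref{rigid} for K3 surfaces or in higher dimension.

\paragraph{Organisation of the article.} Section \ref{sec-construction} embeds toric domains in products with small tori. Section \ref{sec-periods} obtains from this an open set of periods and proves Theorem \ref{main}. Section \ref{sec-obstruction} proves Theorem \ref{rigid} and the corollary. Two approximation lemmas are proved in the appendix.

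\section{The construction}\label{sec-construction}

We fix some notation, give two embeddings, and then combine them.

\paragraph{Toric domains and profiles.}
The plane carries the form $dx\wedge dy$ and the cylinder $\R/\Z\times\R$ carries $d\theta\wedge dp$. The \emph{polar map} $(\theta,p)\mapsto\sqrt{p/\pi}\,e^{-2\pi i\theta}$ embeds $\{p>0\}$ symplectically in $\C$. We write $\T^2(a)=\R/\Z\times\R/a\Z$ for the torus of area $a$, and $P(a_0,\dots,a_k)$ for the product of closed discs of areas $a_0,\dots,a_k$. For $z\in\C^k$, put $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_k|^2)$. Fix $b>0$ such that $\mu$ maps each domain of $K$ into $[0,b]^n$.

\begin{defn}
A \emph{profile} in $k$ variables is a smooth function $f\colon\R^k\to(0,\infty)$ which is non-increasing in each variable. We set
\[X(f)=\{(w,z)\in\C\times\C^k:\ \mu(z)\in[0,b]^k,\ \pi|w|^2\leq f(\mu(z))\}.\]
Its volume is $|f|:=\int_{[0,b]^k}f$. When $k=0$, a profile is a positive number and $X(f)$ is a disc.
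\end{defn}

\begin{lem}\label{profile}
If $X$ is one of the domains of $K$ and $\delta>0$, there is a profile $f$ in $n-1$ variables with $X\subset X(f)$ and $|f|\leq\vol X+\delta$.
\end{lem}

The proof is in the appendix. We also use the following standard way of turning discs into rectangles; see \cite{traynor} and \cite[Lemma 3.1.5]{schlenk-book}.

\begin{lem}\label{cut}
For $r,\eta>0$, there is an area-preserving embedding $z\mapsto(s,t)$ of the disc $\{\pi|z|^2\leq r\}$ into $\R^2$, with either prescribed orientation, such that $0<s<1$ and $0<t<\pi|z|^2+\eta$.
\end{lem}

Given $\lambda>0$, we can apply this to $w/\sqrt\lambda$ and set $(x,y)=(t,\lambda s)$. This gives symplectic coordinates on the disc $\{\pi|w|^2\leq\lambda r\}$ in which
\begin{equation}\label{cutw}
0<y<\lambda,\qquad 0<x<\pi|w|^2/\lambda+\eta .
\end{equation}

\paragraph{Winding around a small torus.}
Polterovich observed that a linear shear embeds a large ball in $\T^2(a)\times\R^2$; see \cite{guth}, and see \cite{lms} for other shears into tori. We add a non-linear shear which stacks the successive turns on one another without gaps.

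\begin{prop}\label{wind}
Let $f$ be a profile in $k\geq1$ variables and let $\delta>0$. There are $a_0\in(0,1]$ and a profile $g$ in $k-1$ variables, with $|g|\leq|f|+\delta$, such that $X(\lambda f)$ embeds in $\T^2(a)\times X(\lambda g/a)$ for all $\lambda\geq1$ and $0<a\leq a_0$.
\end{prop}

\begin{proof}
Write $z=(z_1,z')$ and $p'=\mu(z')$. For a small $\eta\in(0,1)$, put
\[h(p,p')=f(p-\eta,p')+\eta,\qquad m(p')=\int_0^{b+2\eta}\bigl(h(s,p')+\eta\bigr)\,ds,\]
\[u(p,p')=\frac1{m(p')}\int_0^p\bigl(h(s,p')+\eta\bigr)\,ds .\]
Then $m$ is a profile, and $|m|\to|f|$ as $\eta\to0$. The function $u$ is increasing in $p$, with $u(0,p')=0$ and $u(b+2\eta,p')=1$. By uniform continuity of $h$, there is $a_0\in(0,\eta]$ such that
\begin{equation}\label{gap}
u(p,p')+\frac{a\,h(p,p')}{m(p')}<u(p+a,p')\leq1
\end{equation}
for $0<a\leq a_0$, $p\in[0,b+\eta]$ and $p'\in[0,b]^{k-1}$. Put $g=m+a_0(b+2\eta)$, and take $\eta$ so small that $|g|\leq|f|+\delta$. None of these choices depends on $\lambda$.

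Apply \eqref{cutw} to $w$. Apply Lemma \ref{cut} to $z_1$, and regard $(s,t)$ as a point $(\theta,p)$ of the cylinder. Since $\pi|z_1|^2>p-\eta$ and $f$ is non-increasing, this embeds $X(\lambda f)$ in the subset of $\R^2\times(\R/\Z\times\R)\times\C^{k-1}$ defined by
\[0\leq y\leq\lambda,\qquad 0\leq x\leq h(p,p'),\qquad 0\leq p\leq b+\eta,\qquad p'\in[0,b]^{k-1}.\]

We now apply two Hamiltonian diffeomorphisms, with the convention $\dot x=\partial H/\partial y$, $\dot y=-\partial H/\partial x$. Both Hamiltonians are smooth in $z'$, and both flows preserve $p$ and $p'$. The time-one map of $xy\log(a/m(p'))$ multiplies $x$ by $a/m(p')$ and $y$ by $m(p')/a$. The time-one map of $y\,u(p,p')$ preserves $y$ and adds $u(p,p')$ to $x$. These maps also change $\theta$ and the arguments of the coordinates of $z'$, on which we impose no condition. The image therefore lies in the compact set $S$ defined by $0\leq p\leq b+\eta$, $p'\in[0,b]^{k-1}$ and
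\[0\leq y\leq\frac{\lambda m(p')}a,\qquad u(p,p')\leq x\leq u(p,p')+\frac{a\,h(p,p')}{m(p')}.\]
By \eqref{gap}, we have $0\leq x<1$ on $S$.

Finally, consider the map to $\T^2(a)\times(\R/\Z\times\R)\times\C^{k-1}$ given by
\[\Phi(x,y,\theta,p,z')=(x-\theta \bmod 1,\ y\bmod a,\ \theta,\ p+y,\ z').\]
It is a local symplectomorphism, because
\[d(x-\theta)\wedge dy+d\theta\wedge d(p+y)=dx\wedge dy+d\theta\wedge dp.\]
Suppose that two points of $S$ have the same image. They have the same $\theta$ and $z'$, hence the same $x$. Their $y$-coordinates differ by a multiple of $a$ and the sums $p+y$ agree. So their $p$-coordinates are $p$ and $p+ja$ for some integer $j\geq0$. If $j\geq1$, then \eqref{gap} gives
\[x<u(p+a,p')\leq u(p+ja,p')\leq x,\]
which is impossible. Hence $j=0$ and the points coincide. Thus $\Phi$ is injective on the compact set $S$, and so on a neighbourhood of $S$.

Apply the polar map to $(\theta,p+y+\eta)$. The resulting coordinate $w$ satisfies
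\[\pi|w|^2\leq\lambda m(p')/a+b+2\eta\leq\lambda g(p')/a.\qedhere\]
\end{proof}

\paragraph{Long domains.}
The domain $X(\lambda g/a)$ is very long in the direction of $w$. We show that a long domain almost fills a polydisc. The map that moves its fibres is the lifting map of symplectic folding \cite{lm,schlenk-book}. The idea of averaging a function along a Hamiltonian isotopy appears in \cite{polterovich}.

\begin{lem}\label{path}
Let $h\geq0$ be a continuous function with compact support on $\R^k$, let $C\subset\R^k$ be a cube, and let $\gamma>0$. There is a smooth path $\tau\colon\R\to C$ such that, for all $p\in\R^k$,
\[\int_0^1h(p-\tau(s))\,ds\leq\frac1{\vol C}\int_{\R^k}h+\gamma .\]
\end{lem}

The proof is in the appendix.

\begin{prop}\label{long}
Let $f$ be a profile in $k\geq0$ variables and let $\delta>0$. For every sufficiently large $B$, there is $\lambda_0$ such that for all $\lambda\geq\lambda_0$ the domain $X(\lambda f)$ embeds in $P(\lambda c,B,\dots,B)$, where $cB^k=|f|+\delta$.
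\end{prop}

\begin{proof}
The case $k=0$ is trivial, so let $k\geq1$. For $\eta$ small, choose a smooth function $h\geq0$ supported in $[-1,b+1]^k$, with $\int h\leq|f|+\delta/2$ and
\[h(p)\geq f(p_1-\eta,\dots,p_k-\eta)+\eta\quad\text{on }[0,b+\eta]^k.\]
Apply \eqref{cutw} to $w$ and Lemma \ref{cut} to each $z_j$. This embeds $X(\lambda f)$ in the set
\[0\leq y\leq\lambda,\qquad0\leq x\leq h(p),\qquad\theta\in(0,1)^k,\qquad p\in[0,b+1]^k .\]
Put $C=[2,B-b-2]^k$ and $\bar h=(\vol C)^{-1}\int h$. If $B$ is large, then $\bar h<c$. Choose $\gamma>0$ with $\bar h+4\gamma\leq c$, and then $\tau$ as in Lemma \ref{path}. The map
\[(x,y,\theta,p)\longmapsto\bigl(x+\gamma-\lambda^{-1}\tau'(y/\lambda)\cdot\theta,\ y,\ \theta,\ p+\tau(y/\lambda)\bigr)\]
is a symplectomorphism of $\R^{2k+2}$. For $\lambda$ large, the term $\lambda^{-1}\tau'(y/\lambda)\cdot\theta$ has absolute value at most $\gamma$ on our set. Writing $F(y,p)=h(p-\tau(y/\lambda))+2\gamma$, we see that the image lies in
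\[0\leq y\leq\lambda,\qquad0\leq x\leq F(y,p),\qquad\theta\in(0,1)^k,\qquad p\in[1,B-1]^k .\]
From now on we regard $\theta$ as a point of $\R^k/\Z^k$.

Put $Y(y,p)=\int_0^yF(s,p)\,ds$. Since $F\geq2\gamma$, the map $(y,p)\mapsto(Y,p)$ is a diffeomorphism. Its cotangent lift is
\[(x,y,\theta,p)\longmapsto\bigl(x/F,\ Y,\ \theta-(x/F)\,\partial_pY,\ p\bigr).\]
It is a symplectomorphism of $\R^2\times\R^k/\Z^k\times\R^k$. By the choice of $\tau$, it sends our set into
\[[0,1]\times[0,\lambda(\bar h+3\gamma)]\times\R^k/\Z^k\times[1,B-1]^k .\]
The rectangle formed by the first two factors embeds in the disc of area $\lambda c$. The polar map embeds each of the $k$ annuli in the disc of area $B$.
\end{proof}

\paragraph{The model.}
Long polydiscs fill any connected manifold, by the following result.

\begin{thm}[Schlenk {\cite[Theorem 3]{schlenk-book}}]\label{schlenk}
Let $N$ be a connected symplectic manifold of finite volume, and let $0<\rho<1$. For all sufficiently large $A$, the rescaling of $P(A,1,\dots,1)$ of volume $\rho\vol N$ embeds in $N$.
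\end{thm}

\begin{prop}\label{model}
Let $V>\vol K$, $1\leq\ell<n$ and $d_1,\dots,d_\ell>0$. Let $(N,\beta)$ be a connected symplectic manifold of finite volume and of dimension $2n-2\ell$. Define $t_\eps>0$ by requiring that
\[\T^2(\eps d_1)\times\dots\times\T^2(\eps d_\ell)\times(N,t_\eps\beta)\]
have volume $V$. Then $K$ embeds in this product for all sufficiently small $\eps>0$.
\end{prop}

\begin{proof}
Put $\lambda=\prod_j(\eps d_j)^{-1}$ and $k=n-\ell-1$. To the $i$-th domain of $K$, apply Lemma \ref{profile} once and Proposition \ref{wind} $\ell$ times. The iteration is legitimate because $g$ and $a_0$ in that proposition do not depend on $\lambda$. For small $\eps$, the domain then embeds in $\prod_j\T^2(\eps d_j)\times X(\lambda g_i)$. Here the $g_i$ are profiles in $k$ variables, independent of $\eps$, and we may arrange that $\sum_i|g_i|<V$.

Apply Proposition \ref{long} to each $g_i$, with the same $B$. Finitely many discs embed disjointly in any disc of larger total area. Hence, for small $\eps$, the disjoint union of the $X(\lambda g_i)$ embeds in $P(\lambda c,B,\dots,B)$, where $c$ and $B$ are independent of $\eps$ and $cB^k<V$. The manifold $(N,t_\eps\beta)$ has volume $\lambda V$, and $\lambda c/B\to\infty$ as $\eps\to0$. Theorem \ref{schlenk}, with $\rho=cB^k/V$, finishes the proof.
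\end{proof}

\section{Filling irrational tori and hyperk\"ahler manifolds}\label{sec-periods}

Fix $M$, $\omega$ and $K$ as in Theorem \ref{main}, with $V:=\vol M>\vol K$. We show that $K$ embeds for a non-empty open set of periods, and then that this set contains all irrational periods.

\paragraph{Symplectic forms and periods.}
For a torus, let $\mathscr S$ be the set of linear symplectic forms with the orientation of $\omega$. Such a form is determined by its class. Put $G=SL(2n,\R)$ and $\Gamma=SL(2n,\Z)$.

For a hyperk\"ahler manifold, let $\mathscr S$ be the set of forms on $M$ that are K\"ahler for some complex structure deformed from the given one through hyperk\"ahler manifolds. It carries the $C^\infty$ topology. Let $q$ be the Beauville--Bogomolov--Fujiki form on $H^2(M,\R)$. Its signature is $(3,b_2-3)$, and $b_2\geq4$ because of the Lagrangian fibration. The volume of a form in $\mathscr S$ is a fixed multiple of $q^{n/2}$. We use the following version of the Torelli theorem.

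\begin{thm}[Amerik--Verbitsky \cite{av}, Verbitsky \cite{verbitsky-torelli}]\label{torelli}
The map $\omega'\mapsto[\omega']$ from $\mathscr S$ to $\{q>0\}$ is open and surjective, and cohomologous forms of $\mathscr S$ are isotopic. The diffeomorphisms preserving $\mathscr S$ induce a subgroup of finite index of $O(H^2(M,\Z),q)$.
\end{thm}

In this case, put $G=SO^\circ(q)$ and let $\Gamma$ be the intersection of that subgroup with $G$.

In both cases $\Gamma$ is a lattice in $G$. Let $\mathscr D\subset H^2(M,\R)$ be the set of classes of forms of volume $V$ in $\mathscr S$. The group $G$ acts transitively on $\mathscr D$. The identity component of a stabiliser is $Sp(2n,\R)$ in the first case and $SO^\circ(2,b_2-3)$ in the second. Let $\mathscr O\subset\mathscr D$ be the set of classes for which $K$ embeds in the corresponding symplectic manifold. It is well defined and $\Gamma$-invariant.

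\paragraph{An open set of periods.}

\begin{prop}\label{open}
The set $\mathscr O$ is open and non-empty.
\end{prop}

\begin{proof}
An embedding of $K$ is defined on a union of star-shaped neighbourhoods of its components. On this union, a small closed perturbation of the symplectic form has a small primitive. Moser's argument then corrects the embedding near $K$. Since the period map is open, so is $\mathscr O$.

For a torus, Proposition \ref{model} with $\ell=1$ and $N$ a linear torus of dimension $2n-2$ gives a point of $\mathscr O$.

Now let $M$ be hyperk\"ahler, and write $n=2\ell$. Deform the complex structure so that there is a holomorphic Lagrangian fibration $\varpi\colon M\to Z$. Choose a hyperk\"ahler metric of volume $V_1$, with $\vol K<V_1<V$. Denote its K\"ahler form by $\omega_1$ and its holomorphic symplectic form by $\omega_2+i\omega_3$. By hyperk\"ahler rotation,
\[\omega_\eps:=\omega_2+\eps\omega_1\]
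belongs to $\mathscr S$. Its volume tends to $V_1$ as $\eps\to0$.

Over a connected Zariski open manifold $Z_0\subset Z$, the map $\varpi$ is a fibration in tori of real dimension $n$ which are Lagrangian for $\omega_2$. Choose an open cell $N^+\subset Z_0$ of full measure, for instance the complement of the cut locus of a point for a complete metric. Choose a connected open set $N\Subset N^+$ such that $\varpi^{-1}(N)$ has volume $V_2>\vol K$. Action-angle coordinates \cite{duistermaat} give
\[\varpi^{-1}(N^+)=\R^n/\Z^n\times N^+,\qquad\omega_2=\sum_jd\theta_j\wedge dI_j,\]
where $I\colon N^+\to\R^n$ is a local diffeomorphism.

On this set we can write $\omega_1=\sigma+d\alpha$, where $\sigma=\frac12\sum\sigma_{ij}\,d\theta_i\wedge d\theta_j$ has constant coefficients. The form $\sigma$ is non-degenerate on the torus, because $\omega_1^\ell$ has non-zero integral over a fibre. The restriction of $H^2(M,\R)$ to a smooth fibre has rank one, by a lemma of Voisin and Matsushita \cite{matsushita}. So $\sigma$ is a real multiple of an integral form. The normal form of integral alternating matrices then gives
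\[(\R^n/\Z^n,\eps\sigma)\cong\T^2(\eps d_1)\times\dots\times\T^2(\eps d_\ell)\]
for some $d_1,\dots,d_\ell>0$ independent of $\eps$.

Apply Moser's argument to the forms $\omega_2+\eps(\sigma+t\,d\alpha)$, $0\leq t\leq1$. On a compact neighbourhood of $\varpi^{-1}(\overline N)$, they are symplectic for small $\eps$ and the Moser vector field is $O(\eps)$. Hence $(\R^n/\Z^n\times N,\ \omega_2+\eps\sigma)$ embeds in $(M,\omega_\eps)$ for small $\eps$.

This manifold is a product. Let $R$ be the inverse of the matrix $(\sigma_{ij})$, and put $\varphi=\theta+\eps^{-1}RI$. Expanding gives
\[\omega_2+\eps\sigma=\frac\eps2\sum_{i,j}\sigma_{ij}\,d\varphi_i\wedge d\varphi_j+\frac1\eps\,\beta,\qquad\beta=-\frac12\sum_{i,j}\sigma_{ij}\,d(RI)_i\wedge d(RI)_j .\]
The form $\beta$ is symplectic on $N$ and does not depend on $\eps$. We have obtained the product $\prod_j\T^2(\eps d_j)\times(N,\beta/\eps)$, whose volume is $V_2$ for every $\eps$.

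By Proposition \ref{model}, $K$ embeds in $(M,\omega_\eps)$ for small $\eps$. Multiply $\omega_\eps$ by a constant larger than $1$ to reach the volume $V$. Since the components of $K$ are star-shaped, $K$ still embeds.
\end{proof}

\paragraph{From almost every period to every irrational period.}
The stabilisers of the action of $G$ on $\mathscr D$ are not compact. By the Howe--Moore theorem \cite{zimmer}, $\Gamma$ acts ergodically on $\mathscr D$, so $\mathscr O$ already has full measure. Because $\mathscr O$ is open, we can say more.

\begin{thm}[Ratner \cite{ratner}]
Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $H$ be a subgroup generated by unipotent one-parameter subgroups. Then the closure of $\Gamma H$ is $\Gamma L$, for a closed connected subgroup $L\supset H$ in which $\Gamma\cap L$ is a lattice.
\end{thm}

The next proposition is due to Entov and Verbitsky \cite{ev1}; we recall its short proof.

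\begin{prop}\label{dense}
If $v\in\mathscr D$ is irrational, then $\Gamma v$ is dense in $\mathscr D$.
\end{prop}

\begin{proof}
Let $H$ be the identity component of the stabiliser of $v$. It is semisimple without compact factors, and so is generated by unipotent one-parameter subgroups. The $H$-module $\mathfrak g/\mathfrak h$ is irreducible: it is the primitive part of $\bigwedge^2\R^{2n}$ in the first case and $\R^{2,b_2-3}$ in the second. Hence the group $L$ in Ratner's theorem is $H$ or $G$.

Suppose that $L=H$. By Borel's density theorem, $\Gamma\cap H$ and $H$ fix the same vectors of $H^2(M,\R)$, namely the line $\R v$. Since $\Gamma$ acts by integral matrices, this line is rational, contrary to the hypothesis. So $L=G$, and $\Gamma v=\Gamma Hv$ is dense.
\end{proof}

By Propositions \ref{open} and \ref{dense}, the orbit of $[\omega]$ meets $\mathscr O$. As $\mathscr O$ is invariant, it contains $[\omega]$. The volume condition is clearly necessary, so Theorem \ref{main} is proved.

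\section{An obstruction in dimension four}\label{sec-obstruction}

\paragraph{ECH capacities.}
Hutchings \cite{hutchings} associates to every four-dimensional Liouville domain $D$, not necessarily connected, numbers $0=c_0(D)<c_1(D)\leq c_2(D)\leq\cdots$. We use the following properties.
\begin{enumerate}
\item If $D$ embeds in the interior of $D'$, then $c_j(D)\leq c_j(D')$.
\item $c_j(D_1\sqcup\dots\sqcup D_k)=\max\{\sum_ic_{j_i}(D_i):\ \sum_ij_i=j\}$.
\item For the ball $B(r)=\{\pi|z|^2\leq r\}$ we have $c_j(B(r))=dr$, where $d\geq0$ is the integer with $d^2+d\leq2j\leq d^2+3d$. In particular $c_j(B(r))\leq r\sqrt{2j}$.
\item If $D$ is smooth and star-shaped, then $c_1(D)$ is a non-empty sum of periods of closed Reeb orbits on $\partial D$; see also \cite{cgh}. So $c_1(D)$ is at least the smallest such period, $T_{\min}(\partial D)$.
\end{enumerate}

Suppose that $k$ disjoint copies of $D$ embed in the interior of $B(r)$. The first three properties give $k\,c_j(D)\leq c_{jk}(B(r))\leq r\sqrt{2jk}$. Since $\vol B(r)=r^2/2$, this reads
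\begin{equation}\label{ech}
k\,c_j(D)^2\leq4j\,\vol B(r).
\end{equation}

We also need domains for which $c_1^2$ is much larger than the volume. Every tight contact form on $S^3$ is induced by a star-shaped hypersurface of $\R^4$, so the following result provides them.

\begin{thm}[Abbondandolo--Bramham--Hryniewicz--Salom\~ao \cite{abhs}]\label{abhs}
The ratio $T_{\min}(\partial D)^2/\vol D$ is unbounded on the set of smooth star-shaped domains $D\subset\R^4$.
\end{thm}

\paragraph{Passing to the universal cover.}

\begin{proof}[Proof of Theorem \ref{rigid}]
Write the torus as $\R^4/\Lambda$, with the standard form and a lattice $\Lambda$ of covolume $V$. Since $D$ is simply connected, its embedding lifts to $\R^4$. The translates of the lifted image by $\Lambda$ are pairwise disjoint. This image is bounded, so the number $k(r)$ of translates contained in the interior of $B(r)$ satisfies $k(r)\sim\vol B(r)/V$ as $r\to\infty$. Letting $r\to\infty$ in \eqref{ech} gives $c_j(D)^2\leq4jV$.

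By Theorem \ref{abhs} and rescaling, there is a domain $D$ with $T_{\min}(\partial D)=3$ and $\vol D<\eps$. Then $c_1(D)\geq3$, and every linear torus in which $D$ embeds has volume at least $9/4$.
\end{proof}

\begin{rem}
Theorems \ref{main} and \ref{rigid} together give $c_j(X)\leq2\sqrt{j\vol X}$ for every smooth star-shaped complete toric domain $X\subset\C^2$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\delta>0$. By Theorem \ref{main}, $X$ embeds in a linear torus and fills a proportion greater than $1-\delta$ of it. Lifting gives a periodic packing of $\R^{2n}$ by symplectic images of $X$, of density greater than $1-\delta$. Choose finitely many disjoint Darboux cubes filling a proportion greater than $1-\delta$ of $W$. Shrink the periodic packing by a factor $s$ and keep the copies that lie in these cubes. As $s\to0$, their number is asymptotic to $As^{-2n}$, for a constant $A$ with $A\vol X>(1-\delta)^2\vol W$. Given a large $k$, define $s$ by $As^{-2n}=(1+\delta)k$ and keep $k$ of the copies. This shows that
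\[\liminf_{k\to\infty}p_k(X,W)\geq\frac{(1-\delta)^2}{1+\delta},\]
which proves the first assertion.

For the second, \eqref{ech} with $j=1$ gives $p_k(D,B^4)\leq4\vol D/c_1(D)^2$ for every $k$. By Theorem \ref{abhs}, this bound can be made arbitrarily small.
\end{proof}

\appendix
\section*{Appendix: Profiles and equidistributed paths}

\begin{proof}[Proof of Lemma \ref{profile}]
For $p\in\R^{n-1}$, let $p_+$ be obtained by replacing the negative coordinates of $p$ by zero. Let $h(p)$ be the largest $t$ such that $(t,p_+)\in\mu(X)$, and put $h(p)=0$ if there is none. The function $h$ is bounded and measurable. It is non-increasing in each variable because $X$ is complete, and $\int_{[0,b]^{n-1}}h=\vol X$.

Let $\rho_\eta$ be a smooth probability density supported in $[0,\eta]^{n-1}$, and put $f=h*\rho_\eta+\eta$. Then $f$ is a profile. We have $f>h$, since $h(p-s)\geq h(p)$ for $s$ in the support of $\rho_\eta$. Hence $X\subset X(f)$. Finally $f\to h$ in $L^1_{\mathrm{loc}}$ as $\eta\to0$, so $|f|\to\vol X$.
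\end{proof}

\begin{proof}[Proof of Lemma \ref{path}]
Divide $C$ into $J$ equal small cubes, with centres $\tau_1,\dots,\tau_J$. Since $h$ is uniformly continuous, for a fine enough subdivision we have, for every $p$,
\[\frac1J\sum_{i=1}^Jh(p-\tau_i)\leq\frac1{\vol C}\int_Ch(p-t)\,dt+\frac\gamma2\leq\frac1{\vol C}\int_{\R^k}h+\frac\gamma2 .\]
Take a smooth path in $C$ which, during the interval $[0,1]$, rests at each $\tau_i$ for a time $(1-\kappa)/J$ and spends the remaining time $\kappa$ moving between these points. It has the required property as soon as $\kappa\max h\leq\gamma/2$.
\end{proof}

\end{document}
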